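\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator*{\E}{\mathsf{E}}
\newcommand{\pr}{\mathsf{Pr}}
\newcommand{\cov}{\mathsf{Cov}}
\newcommand{\adv}{\mathsf{Adv}}
\newcommand{\gap}{\mathsf{Gap}}
\newcommand{\clique}{\mathsf{Clique}}
\newcommand{\dnf}{\ensuremath{\mathsf{DNF}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}

\title{DNF Sparsification and the Monotone Complexity\\
of Clique at a Single Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
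Rossman proved that a monotone circuit needs size $\omega(n^{k/4})$ to
solve the $k$-clique problem on random graphs at two well-separated edge
densities. He asked whether one density is enough for a lower bound. We
show that it is. For $4000 \le k \le n^{c}$, where $c$ is an absolute
constant, and for every $p$, no monotone circuit of size $n^{k/70}$
predicts whether $G(n,p)$ has a $k$-clique better than a constant function
does, up to an additive $n^{-c}$. There is no restriction on depth. The
bound is optimal up to the constant in the exponent, which is conjectured
to be $1/4$.

The proof sparsifies \dnf s with respect to a kind of noise that cannot be
seen in a random graph. It also gives lower bounds for the planted clique
problem above the statistical threshold: monotone circuits need size
$n^{\Omega(\eps^2\log n)}$ to detect a clique of size $(3-\eps)\log_2 n$
planted in $G(n,1/2)$.
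\end{abstract}
\newpage

\section{Introduction}

The Erd\H{o}s--R\'enyi graph $G(n,p)$ has been a candidate source of hard
instances for clique problems since the work of Karp \cite{Karp76}. Let
$\clique_k$ be the Boolean function that tells whether an $n$-vertex graph
contains a $k$-clique. For fixed $k$, the interesting densities are the
thresholds $p=\Theta(n^{-2/(k-1)})$, where both answers have constant
probability. One expects $\clique_k$ to need circuits of size
$n^{\Omega(k)}$ on average at any such density.

In this paper we prove this for monotone circuits. These have AND and OR
gates of fan-in two, their inputs are edge variables and constants, and
their size is the number of gates. We measure a circuit against the better
of the two constant functions.

\begin{definition}
Let $G\sim G(n,p)$. The advantage of a circuit $C$ on $\clique_k$ is
\[
\adv_{k,p}(C)=\pr[C(G)=\clique_k(G)]-\max_{y\in\{0,1\}}\pr[\clique_k(G)=y].
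\]
\end{definition}

Our main result is that small monotone circuits have polynomially small
advantage at every density.

\begin{theorem}\label{th:main}
Let $c=10^{-4}$ and let $n$ be sufficiently large. For every integer $k$
with $4000\le k\le n^{c}$, every $p\in[0,1]$ and every monotone circuit $C$
of size at most $n^{k/70}$,
\[
\adv_{k,p}(C)\le n^{-c}.
\]
\end{theorem}

The closest earlier result is due to Rossman \cite{Rossman14}. For fixed
$k$, he showed that a monotone circuit needs size $\omega(n^{k/4})$ if it is
correct with high probability at \emph{two} sufficiently separated
thresholds, such as $n^{-2/(k-1)}$ and $2n^{-2/(k-1)}$. He also gave
monotone circuits of size $n^{k/4+O(1)}$, and he left the case of a single
threshold open. Theorem \ref{th:main} answers his question up to the
constant in the exponent. It does not recover the constant $1/4$.

\begin{corollary}\label{cor:threshold}
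Fix $k\ge 4000$ and $a>0$, and let $p=an^{-2/(k-1)}$. Monotone circuits that
compute $\clique_k$ on $G(n,p)$ with probability $1-o(1)$ have size more
than $n^{k/70}$ for all large $n$.
\end{corollary}

We know of no earlier lower bound for this problem whose exponent grows
with $k$. At a single density, such bounds were known for $\clique_k$
against bounded-depth circuits \cite{Rossman08}, and for a $k$-cycle problem
against monotone formulas \cite{Rossman15}. The monotone circuit lower
bounds of \cite{Razborov85,AB87,CKR22,BM25} take isolated cliques as their
positive inputs, and these look nothing like $G(n,p)$. One reason for the
difficulty is a theorem of Berkowitz \cite{Berkowitz82}: on inputs with a
fixed number of edges, monotone circuits are as strong as general circuits,
up to polynomial factors. So a proof has to rely on the fluctuation of the
number of edges, which is only $O(n)$ within a single $G(n,p)$.

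Since $k$ may grow with $n$, Theorem \ref{th:main} also covers the uniform
distribution. All logarithms written $\log$ are to base $2$.

\begin{corollary}\label{cor:half}
For infinitely many $n$ there is a $k=(2+o(1))\log n$ such that no monotone
circuit of size $n^{(\log n)/36}$ computes $\clique_k$ on more than a
$1/2+o(1)$ fraction of all $n$-vertex graphs.
\end{corollary}

\subsection{Planted Cliques and Monotone Tests}

In the planted clique problem \cite{Jerrum92,Kucera95}, one must tell a
random graph from a random graph to which a clique has been added. We write
$K_A$ for the set of all pairs inside a vertex set $A$.

\begin{definition}
Let $G\sim G(n,p)$, and let $A$ be a uniformly random $k$-subset of $[n]$,
independent of $G$. The gap of a circuit $C$ is
\[
\gap_{k,p}(C)=\pr[C(G\cup K_A)=1]-\pr[C(G)=1].
\]
\end{definition}

For $p=1/2$ and $k\le(2-\eps)\log n$, every test has gap $o(1)$. For
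$k\ge(2+\eps)\log n$, exhaustive search gives a monotone circuit of size
$n^{O(\log n)}$ with gap $1-o(1)$. For $k\gg\sqrt n$ it is enough to count
edges. Between the last two regimes, polynomial size is conjectured to be
insufficient. The monotone lower bounds cited above do not apply to this
problem, because their negative inputs are noticeably denser than their
positive ones.

\subsubsection*{Our Results}

We derive Theorem \ref{th:main} from a bound on the gap. The same bound
remains valid some distance past the statistical threshold.

\begin{theorem}\label{th:planted}
Fix $\eps\in(0,1)$, let $n$ be sufficiently large, and let
$k\le(3-\eps)\log n$. Every monotone circuit $C$ of size at most
$n^{(\eps^2/120)\log n}$ has $\gap_{k,1/2}(C)\le n^{-\eps/300}$.
\end{theorem}

For denser graphs we can go much further. In Section \ref{sec:dense} we
show that when $p=1-n^{-a}$ for a small constant $a$, monotone circuits of
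size $2^{n^{\Omega(1)}}$ miss a planted clique whose size is nearly the
square of the clique number.

Our starting point is the \dnf\ sparsification of Gopalan, Meka and
Reingold \cite{GMR13}. They replace quasi-sunflowers by their cores until
few terms remain, and this turns any narrow \dnf\ into a short upper
approximator. Applied at every gate, the procedure shows that a small
monotone circuit which accepts a well-spread planted set also accepts
independent random noise. This step is essentially known; see Section
\ref{sec:sparsify}.

What is new here is the choice of variables. Split the planted clique into
a set $T$ of \emph{hubs} and a remainder $B$. Each part is too small to be
noticed on its own, so both parts can be fixed in the background. Only the
edges between $T$ and $B$ are left. We bundle all the edges from a vertex
$v$ to $T$ into one variable. In these variables the planted set $B$ is so
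well spread that noise which joins fewer than $\sqrt n$ random vertices to
$T$ is already enough. Such noise is statistically invisible, so the
argument never leaves $G(n,p)$.

\section{DNF Sparsification under Sparse Noise}\label{sec:sparsify}

In this section $V$ is a set of at most $N$ variables, where $N\ge2$. We
identify an assignment with the set of its true variables, and a monotone
\dnf\ with its family of terms. We fix $\rho\in(0,1]$, and $Z$ denotes a
random subset of $V$ that contains each variable independently with
probability $\rho$.

\begin{definition}
A monotone \dnf\ is $r$-sparse if, for every $\ell\ge0$, it has at most
$r^\ell$ terms of size $\ell$.
\end{definition}

\subsection{Sparsifying a Single Formula}

We will use $\rho<N^{-1/2}$. Ordinary sunflowers are useless at this
density: one needs about $\rho^{-\ell}$ disjoint petals of size $\ell$,
which leads to a bound of $\rho^{-\ell^2}$ terms. Rossman's quasi-sunflowers
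\cite{Rossman14} lower this to about $\rho^{-\ell}$. We include the short
proof in the form we need. It rests on Janson's inequality.

\begin{fact}[{\cite[Theorem 2.14]{JLR00}}]\label{fct:janson}
Let $P_1,\dots,P_m$ be nonempty subsets of $V$. Let
$\mu=\sum_i\pr[P_i\subseteq Z]$ and $\nu=\sum\pr[P_i\cup P_j\subseteq Z]$,
where the second sum is over all ordered pairs $(i,j)$ with
$P_i\cap P_j\neq\emptyset$, including $i=j$. Then the probability that $Z$
contains no $P_i$ is at most $\exp(-\mu^2/(2\nu))$.
\end{fact}

\begin{lemma}[Quasi-Sunflower Lemma]\label{lem:sunflower}
Let $\ell\ge1$, $\gamma\ge1$ and $r\ge4\ell\gamma/\rho$. Let $\F$ be a
family of more than $r^\ell$ sets of size $\ell$. Then some proper subset
$Y$ of a member of $\F$ satisfies
\[
\pr[\text{no member of $\F$ is contained in } Y\cup Z]\le e^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Write $\F_Y$ for the members of $\F$ that contain $Y$. Choose $Y$ maximal
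subject to $|\F_Y|>r^{\ell-|Y|}$ and $|Y|\le\ell$. The empty set qualifies,
and no set of size $\ell$ does. So the petals $P=S\setminus Y$, for
$S\in\F_Y$, have a common size $t$ with $1\le t\le\ell$.

Let $m=|\F_Y|$. By maximality, each nonempty set $X$ lies in at most
$r^{-|X|}m$ petals. Apply Fact \ref{fct:janson} to the petals. We have
$\mu=m\rho^t$, and grouping pairs of petals by their intersection gives
\[
\nu\le m\sum_{j=1}^t\binom tj r^{-j}m\,\rho^{2t-j}
=\mu^2\left(\Big(1+\frac1{r\rho}\Big)^t-1\right)
\le\mu^2\big(e^{1/(4\gamma)}-1\big)\le\frac{\mu^2}{2\gamma}.
\]
Hence $Z$ contains no petal with probability at most $e^{-\gamma}$.
\end{proof}

The next lemma is a $\rho$-biased version of the upper approximator in
\cite{GMR13}.

\begin{lemma}\label{lem:sparsify}
Let $\gamma\ge1$ and $r=4W\gamma/\rho$. For every monotone \dnf\ $f$ of
width at most $W$ there is an $r$-sparse monotone \dnf\ $f_u$ of width at
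most $W$ such that $f\le f_u$ and
\[
\pr[f_u(Z)\ne f(Z)]\le N^We^{-\gamma}.
\]
\end{lemma}

\begin{proof}
At all times we keep only the minimal terms. If there are more than
$r^\ell$ terms of some size $\ell$, take the set $Y$ that Lemma
\ref{lem:sunflower} gives for them, and add $Y$ as a term. This can only
increase the function. It changes the value at $Z$ only if $Y\subseteq Z$
and $Z$ contains none of the old terms, which has probability at most
$e^{-\gamma}$.

The set $Y$ was a proper subset of a minimal term. So it was rejected
before this step and is accepted from now on, and no set is added twice.
As $|Y|<W$, there are at most $\sum_{j<W}N^j\le N^W$ steps. When the process
stops, the formula is $r$-sparse. A union bound over the steps gives the
error.
\end{proof}

\subsection{Sparsifying a Circuit}

We now apply Lemma \ref{lem:sparsify} at every gate. This is Razborov's
method of approximations \cite{Razborov85,AB87}. Criteria of the same kind
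appear in \cite{HR00,Rossman14,CKR22}, and \cite{CFMSY26} has a recent
account. We need a version with small additive error in which the planted
set is spread only with high probability.

\begin{definition}
Let $B$ be a random subset of $V$. Call a set $S$ heavy if $1\le|S|\le W$
and $\pr[S\subseteq B]>\sigma^{|S|}$. We say that $B$ is
$(\sigma,W,\tau)$-spread if it contains a heavy set with probability at
most $\tau$.
\end{definition}

\begin{theorem}\label{th:compare}
Let $w\ge2$ be an integer, let $B$ be $(\sigma,2w,\tau)$-spread, and suppose
that
\[
\theta:=\frac{32w^2(\ln N)\,\sigma}{\rho}\le\frac12 .
\]
If $f$ has a monotone circuit of size at most $s$, then
\[
\pr[f(B)=1]\le\pr[f(Z)=1]+\tau+2\theta+s\big(2\theta^w+N^{-2w}\big).
\]
\end{theorem}

\begin{proof}
We use Lemma \ref{lem:sparsify} with $W=2w$ and $\gamma=4w\ln N$. Then
$r\sigma=\theta$, and each application has error at most $N^{-2w}$.

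To each node $g$ of the circuit we assign an $r$-sparse \dnf\ $\tilde g$
whose terms have size less than $w$. A variable or a constant is assigned
itself. Suppose $g=g_1\circ g_2$ with $\circ\in\{\wedge,\vee\}$. Then
$\tilde g_1\circ\tilde g_2$ is a \dnf\ of width less than $2w$, and we let
$g_u$ be its sparsification. The terms of $g_u$ of size less than $w$ form
$\tilde g$, and the other terms are \emph{discarded}. Let $e$ be the OR of
the terms discarded at all gates. It has at most $sr^\ell$ terms of size
$\ell$ for $w\le\ell\le2w$, and no other terms.

Two statements hold for every node $g$, by induction along the circuit.
\begin{enumerate}
\item We have $g\le\tilde g\vee e$. Indeed,
\[
g\le(\tilde g_1\vee e)\circ(\tilde g_2\vee e)
=(\tilde g_1\circ\tilde g_2)\vee e\le g_u\vee e=\tilde g\vee e .
\]
\item If no sparsification errs on $Z$, then $\tilde g(Z)\le g(Z)$. Indeed,
\[
\tilde g(Z)\le g_u(Z)=\tilde g_1(Z)\circ\tilde g_2(Z)\le g(Z).
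\]
\end{enumerate}
Let $\tilde f$ be the formula at the output. If the empty set is a term of
$\tilde f$, the second statement gives $\pr[f(Z)=1]\ge1-sN^{-2w}$, and the
theorem follows. Otherwise, by the first statement, $f(B)=1$ implies that
$B$ contains a nonempty term of $\tilde f$ or of $e$. The heavy terms
account for probability at most $\tau$. A union bound over the other terms
gives
\[
\pr[f(B)=1]\le\tau+\sum_{\ell\ge1}(r\sigma)^\ell+s\sum_{\ell\ge w}(r\sigma)^\ell
\le\tau+2\theta+2s\theta^w. \qedhere
\]
\end{proof}

\section{Hiding Cliques and Stars}\label{sec:hide}

Theorem \ref{th:compare} needs the noise density $\rho$ to exceed the
spread $\sigma$. Suppose that the variables are single edges and that the
planted set is a clique. A fixed $\ell$-clique has $\binom\ell2$ edges and
is planted with probability about $n^{-\ell}$, so $\sigma$ is at least about
$n^{-2/(\ell-1)}$. The noise then has almost $n^2$ edges and visibly changes
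the density. This is where the second threshold in \cite{Rossman14} comes
from.

In this section we prove the three estimates that let us avoid it.
Throughout, $\delta\in(0,1)$ is fixed and $n$ is sufficiently large in terms
of $\delta$. We assume that
\[
n^{-1/d}\le p\le1
\]
for a real number $d>0$. The clique number of $G(n,n^{-1/d})$ is about $2d$.

We will bound statistical distance by the second moment. If $P$ has density
$L$ with respect to $Q$, then by Cauchy--Schwarz the statistical distance
between them is at most $\frac12\sqrt{\chi^2}$, where $\chi^2=\E_Q[L^2]-1$.

Let $n/2\le m\le n$ and $b\le n^{\delta/5}$. Let $B$ be a uniformly random
$b$-subset of $[m]$, and put $H=G\cup K_B$ for an independent
$G\sim G(m,p)$. Write $X(H)$ for the number of $b$-cliques in $H$, and let
$M=\binom mb p^{\binom b2}$. For every graph $H_0$ and every $b$-set $B_0$,
\begin{equation}\label{eq:joint}
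\pr[H=H_0,\ B=B_0]=\frac{\pr[G=H_0]}{M}\cdot\mathbf 1[K_{B_0}\subseteq H_0].
\end{equation}
So $H$ has density $X/M$ with respect to $G(m,p)$, and given $H$, the set
$B$ is a uniformly random $b$-clique of $H$.

Let $J$ be the size of the intersection of a fixed $b$-set with a uniformly
random one. We have
$\pr[J=j]\le\binom bj(b/m)^j\le(2b^2/n)^j\le n^{-j(1-\delta/2)}$. Therefore
\begin{equation}\label{eq:overlap}
\pr[J=j]\,p^{-\binom j2}\le n^{-\varphi(j)},\qquad\text{where }\
\varphi(j)=j\Big(1-\frac\delta2-\frac j{2d}\Big).
\end{equation}

The first estimate is the standard fact that a small planted clique cannot
be seen.

\begin{lemma}\label{lem:clique}
If $b\le2(1-\delta)d$, then $H$ is within statistical distance
$n^{-\delta/2}$ of $G(m,p)$.
\end{lemma}

\begin{proof}
Expanding $X^2$ as a sum over pairs of $b$-sets gives
$\E[X(G)^2]/M^2=\E[p^{-\binom J2}]$. The values $J=0$ and $J=1$ together
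contribute at most $1$. For $j\le b$ we have $\varphi(j)\ge j\delta/2$. By
\eqref{eq:overlap}, $\chi^2\le\sum_{j\ge2}n^{-j\delta/2}\le2n^{-\delta}$.
\end{proof}

The second estimate says that, even to someone who knows all of $H$, the
vertices of $B$ are well spread.

\begin{lemma}\label{lem:spread}
Suppose that $b+W\le2(1-\delta)d$, and let $\sigma=n^{-1+W/(2d)+3\delta}$.
Conditioned on $H$, the set $B$ is $(\sigma,W,\tau(H))$-spread, where
$\E[\tau(H)]\le2n^{-\delta}$.
\end{lemma}

\begin{proof}
Let $X_S(H)$ count the $b$-cliques of $H$ that contain $S$, so that
$\pr[S\subseteq B\mid H]=X_S(H)/X(H)$. It is enough to show that, with
probability at least $1-2n^{-\delta}$ over $B$ and $G$,
\begin{align}
X(H)&\ge n^{-\delta}M,\label{eq:many}\\
X_S(H)&\le n^{-\delta}\sigma^{|S|}M\qquad
\text{for all } S\subseteq B \text{ with } 1\le|S|\le W.\label{eq:few}
\end{align}
Since $H$ has density $X/M$, inequality \eqref{eq:many} fails with
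probability at most $n^{-\delta}$.

For \eqref{eq:few}, fix $B$ and a subset $S\subseteq B$ of size
$\ell\le W$. A $b$-set that meets $B$ in $j$ vertices is a clique of $H$
with probability $p^{\binom b2-\binom j2}$. If it contains $S$, then
$j\ge\ell$. By \eqref{eq:overlap},
\[
\frac{\E[X_S(H)]}M\le\sum_{j=\ell}^b\pr[J=j]\,p^{-\binom j2}
\le\sum_{j=\ell}^bn^{-\varphi(j)}.
\]
In this sum $j+\ell\le2(1-\delta)d$, and so
\[
\varphi(j)-\varphi(\ell)=(j-\ell)\Big(1-\frac\delta2-\frac{j+\ell}{2d}\Big)
\ge(j-\ell)\frac\delta2 .
\]
The sum is therefore at most
$2n^{-\varphi(\ell)}\le2\sigma^\ell n^{-5\delta\ell/2}$. By Markov's
inequality, $S$ violates \eqref{eq:few} with probability at most
$2n^{\delta-5\delta\ell/2}$. There are at most $b^\ell\le n^{\delta\ell/5}$
subsets of $B$ of size $\ell$. So \eqref{eq:few} fails with probability at
most $2n^\delta\sum_{\ell\ge1}n^{-2.3\delta\ell}\le n^{-\delta}$.
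\end{proof}

The last estimate concerns the noise. For disjoint vertex sets $T$ and $Z$,
let $T\times Z$ denote the set of all edges between them. It is a union of
stars, one centered at each vertex of $Z$.

\begin{lemma}\label{lem:stars}
Fix $T\subseteq[n]$ of size $h$, and let $\rho=n^{-1/2-h/(2d)-\delta}$. Let
$G\sim G(n,p)$, and let $Z$ contain each vertex outside $T$ independently
with probability $\rho$. Then $G\cup(T\times Z)$ is within statistical
distance $n^{-\delta}$ of $G(n,p)$.
\end{lemma}

\begin{proof}
For each $v\notin T$, consider the $h$ edge variables between $v$ and $T$.
Under both distributions, these blocks are independent of each other and of
the remaining edges. Under $G(n,p)$ a block is all ones with probability
$p^h$. Adding $T\times Z$ forces it to be all ones with probability $\rho$,
and leaves it alone otherwise. So one block has
$\chi^2=\rho^2(p^{-h}-1)\le n^{-1-2\delta}$. The quantity $1+\chi^2$ is
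multiplicative over independent blocks. Hence the whole graph has
$\chi^2\le\exp(n^{-2\delta})-1\le2n^{-2\delta}$.
\end{proof}

\section{Lower Bounds at a Single Density}\label{sec:main}

We now combine Theorem \ref{th:compare} with the estimates of the previous
section. We first prove a bound on the gap with free parameters.

\begin{theorem}\label{th:gap}
Fix $\delta\in(0,1)$ and let $n$ be sufficiently large in terms of $\delta$.
Let $d>0$ and $n^{-1/d}\le p\le1$. Let $h,b\ge1$ and $w\ge2$ be integers
such that
\[
h+b+w\le n^{\delta/5},\qquad b+2w\le2(1-\delta)d,\qquad
\alpha:=\frac12-\frac{h+2w}{2d}-5\delta\ge\delta .
\]
Then every monotone circuit $C$ of size at most $n^{\alpha w-\delta}$ has
$\gap_{h+b,p}(C)\le n^{-\delta/3}$.
\end{theorem}

The proof studies the following experiment.

\bigskip
\noindent\fbox{\parbox{0.96\textwidth}{
\textbf{Experiment} \textsf{Hubs}
\begin{enumerate}
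\item Choose a uniformly random $h$-set $T\subseteq[n]$. Let
$V=[n]\setminus T$, and choose a uniformly random $b$-set $B\subseteq V$.
\item Choose $G\sim G(n,p)$ independently. The \emph{background} is
$\Gamma=G\cup K_T\cup K_B$.
\item Put each vertex of $V$ into $Z$ independently with probability
$\rho=n^{-1/2-h/(2d)-\delta}$.
\item The \emph{planted graph} is $\Gamma\cup(T\times B)$. The \emph{noisy
graph} is $\Gamma\cup(T\times Z)$.
\end{enumerate}}}
\bigskip

\begin{proof}[Proof of Theorem \ref{th:gap}]
The planted graph equals $G\cup K_{T\cup B}$, and $T\cup B$ is a uniformly
random set of size $h+b$. So we must compare the acceptance probability of
the planted graph with that of $G(n,p)$. We pass through the noisy graph.

\medskip
\noindent\emph{From the planted graph to the noisy graph.}
Condition on $T$ and $\Gamma$, and define
\[
f(U)=C\big(\Gamma\cup(T\times U)\big)\qquad\text{for } U\subseteq V .
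\]
The function $f$ has a monotone circuit no larger than $C$. To obtain it,
set every edge of $\Gamma$ to $1$. Replace every other edge between $T$ and
a vertex $v\in V$ by the variable of $v$, and set all remaining edges to
$0$.

Given $T$, the edges of $\Gamma$ that meet $T$ are independent of $B$ and of
the graph $H$ that $\Gamma$ induces on $V$. So the conditional distribution
of $B$ is the one in Lemma \ref{lem:spread}, with $m=n-h$. Taking $W=2w$ in
that lemma shows that $B$ is $(\sigma,2w,\tau(H))$-spread, where
$\sigma=n^{-1+w/d+3\delta}$. The conditioning does not affect $Z$.

Apply Theorem \ref{th:compare} with $N=n$. Since $32w^2\ln n\le n^\delta$,
\[
\theta\le n^\delta\cdot n^{-1+w/d+3\delta}\cdot n^{1/2+h/(2d)+\delta}
=n^{-\alpha}\le n^{-\delta}.
\]
For $s=n^{\alpha w-\delta}$ we also have
$s(2\theta^w+n^{-2w})\le3n^{-\delta}$. Averaging over $T$ and $\Gamma$, and
using $\E[\tau(H)]\le2n^{-\delta}$, we get
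\begin{equation}\label{eq:step1}
\pr[C(\Gamma\cup(T\times B))=1]\le\pr[C(\Gamma\cup(T\times Z))=1]+7n^{-\delta}.
\end{equation}

\noindent\emph{From the noisy graph to $G(n,p)$.}
Consider the four random graphs
\[
G\cup K_T\cup(T\times Z)\cup K_B,\qquad
G\cup K_T\cup(T\times Z),\qquad
G\cup K_T,\qquad G .
\]
The first is the noisy graph. For each fixed $T$, the first two are within
distance $n^{-\delta/2}$. This is Lemma \ref{lem:clique} on the vertex set
$V$, since the edges that meet $T$ are independent of those inside $V$. For
each fixed $T$, the second and third are within distance $n^{-\delta}$, by
Lemma \ref{lem:stars}.

The condition $\alpha\ge\delta$ implies $h\le d$ and $\delta<1/2$, so
$h\le2(1-\delta)d$. Lemma \ref{lem:clique}, with $T$ as the random clique in
$[n]$, then shows that the last two graphs are within distance
$n^{-\delta/2}$. Together with \eqref{eq:step1}, this gives
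\[
\gap_{h+b,p}(C)\le2n^{-\delta/2}+8n^{-\delta}\le n^{-\delta/3}. \qedhere
\]
\end{proof}

To pass from the gap to the advantage, we use Harris's inequality
\cite{Harris60}. It states that two increasing functions have nonnegative
covariance under any product distribution. Let
$\lambda=\binom nkp^{\binom k2}$ be the expected number of $k$-cliques in
$G(n,p)$.

\begin{lemma}\label{lem:harris}
Every monotone circuit $C$ satisfies
$\adv_{k,p}(C)\le2\lambda\,\gap_{k,p}(C)$.
\end{lemma}

\begin{proof}
Let $X$ be the number of $k$-cliques, and let $F=\clique_k=\min(X,1)$. Both
$C$ and $X-F=\max(X-1,0)$ are increasing. So Harris's inequality gives
$\cov(C,F)\le\cov(C,X)$. Summing over $k$-sets gives
$\E[CX]=\lambda\,\pr[C(G\cup K_A)=1]$, and hence
$\cov(C,X)=\lambda\,\gap_{k,p}(C)$. Finally, with $x=\E[C]$ and $y=\E[F]$,
\[
\pr[C=F]=xy+(1-x)(1-y)+2\cov(C,F)\le\max(y,1-y)+2\cov(C,F). \qedhere
\]
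\end{proof}

When $\lambda$ is large, $\clique_k$ is nearly constant. This is a routine
second moment calculation, which we give in Appendix \ref{app:moment}.

\begin{fact}\label{fct:moment}
Let $c$, $n$ and $k$ be as in Theorem \ref{th:main}, and let
$\Lambda=n^{3c/2}$. If $\lambda\ge\Lambda$, then $G(n,p)$ has no $k$-clique
with probability at most $2/\Lambda$.
\end{fact}

The theorems of the introduction now follow by choosing parameters.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $d=k/2-1$. If $p<n^{-1/d}$, then
$\lambda\le n^{k-k(k-1)/(k-2)}\le1/n$. The constant $0$ then errs with
probability at most $1/n$, so every circuit has advantage at most $1/n$. If
$\lambda\ge\Lambda$, then Fact \ref{fct:moment} shows in the same way that
every circuit has advantage at most $2/\Lambda\le n^{-c}$.

It remains to treat the case $p\ge n^{-1/d}$ and $\lambda<\Lambda$. Set
\[
\delta=10^{-3},\qquad w=\lfloor k/16\rfloor,\qquad
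h=2w+\lceil\delta k\rceil+2,\qquad b=k-h .
\]
We check the three conditions of Theorem \ref{th:gap}. First,
$h+b+w\le2k\le n^{\delta/5}$. Second,
$b+2w\le(1-\delta)k-2\le2(1-\delta)d$. Third, as $k\ge4000$,
\[
h+2w\le0.251k+3\le0.252(k-2),
\]
which gives $\alpha\ge0.243$. Moreover,
$\alpha w-\delta\ge0.243(k/16-1)-\delta\ge k/70$. Thus
$\gap_{k,p}(C)\le n^{-\delta/3}=n^{-10c/3}$. By Lemma \ref{lem:harris},
\[
\adv_{k,p}(C)\le2n^{3c/2-10c/3}\le n^{-c}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:threshold} and \ref{cor:half}]
In Corollary \ref{cor:threshold}, the number of $k$-cliques converges to a
Poisson variable with positive mean \cite[Theorem 3.19]{JLR00}. So both
constants err with probability $\Omega(1)$, and Theorem \ref{th:main}
applies.

For Corollary \ref{cor:half}, take a large $k$, and let $y_n$ be the
probability that $G(n,1/2)$ has a $k$-clique. Deleting a random vertex
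destroys a given $k$-clique with probability $k/n$, so
$y_n-y_{n-1}\le k/n$. Let $n$ be the least integer with $y_n\ge1/2$. The
clique number of $G(n,1/2)$ is $(2+o(1))\log n$ with high probability
\cite{BE76}. Hence $k=(2+o(1))\log n$ and $y_n=1/2+o(1)$ as $k\to\infty$.
Since $k/70\ge(\log n)/36$ for large $k$, Theorem \ref{th:main} gives the
claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:planted}]
Let $d=\log n$, so that $n^{-1/d}=1/2$. Set
\[
\delta=\frac{\eps}{100},\qquad h=\lceil(1-\eps/2)d\rceil,\qquad
b=\lceil(2-\eps/2)d\rceil,\qquad w=\lfloor\eps d/8\rfloor .
\]
For large $n$ we have $h+b+w\le n^{\delta/5}$ and
$b+2w\le(2-\eps/4)d+1\le2(1-\delta)d$. Also
\[
\alpha\ge\frac\eps8-\frac1{2d}-\frac\eps{20}\ge0.07\eps ,
\]
and so $\alpha w-\delta\ge\eps^2d/120$. Theorem \ref{th:gap} gives
$\gap_{h+b,1/2}(C)\le n^{-\eps/300}$. The gap of a monotone circuit can only
grow with the size of the planted clique, and $k\le h+b$.
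\end{proof}

\section{A Quadratic Gap for Dense Graphs}\label{sec:dense}

Let $p=1-q$, where $q$ is polynomially small. By a first moment bound, the
clique number of $G(n,p)$ is at most $2(\ln n)/q+1$ with high probability.
Any larger planted clique is therefore detectable by exhaustive search.
Taking complements, this is the problem of detecting a planted independent
set in a sparse random graph.

\subsection{Our Result}

\begin{theorem}\label{th:dense}
Fix $\eps\in(0,1)$ and $0<a\le\eps/100$, and let $n$ be sufficiently large.
Let $q=n^{-a}$ and $k\le q^{-(2-\eps)}$. Every monotone circuit $C$ of size
at most $2^{n^{a\eps/8}}$ has $\gap_{k,1-q}(C)\le n^{-a\eps/5}$.
\end{theorem}

No hubs are needed here. Most pairs inside the planted clique are already
edges, and the missing pairs form a locally sparse graph. Single edges are
thus well spread. We hide the noise by confining it to a small random set
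of vertices. Let
\[
u=\lfloor n^{0.4}\rfloor,\qquad \rho=u^{-1/2},\qquad \beta=2-\eps/2,\qquad
w=\lfloor q^{-\eps/8}/2\rfloor .
\]
Choose $G\sim G(n,1-q)$ and, independently, a uniformly random $u$-set
$U\subseteq[n]$ and a uniformly random $k$-set $A\subseteq U$. Put
$V=K_U\setminus G$ and $B=K_A\setminus G$. Let $Z$ contain each pair in $V$
independently with probability $\rho$.

\begin{lemma}\label{lem:dense-spread}
Let $\sigma=(k/u)^{1/\beta}$. Conditioned on $G$ and $U$, the set $B$ is
$(\sigma,2w,\tau(G,U))$-spread, where $\E[\tau(G,U)]\le8q^{\eps/4}$.
\end{lemma}

\begin{proof}
Call a set of $v\le2w$ vertices \emph{crowded} if more than $\beta v$ of its
pairs are missing from $G$. With $t=\lfloor\beta v\rfloor+1>v$, a fixed
$v$-set is crowded with probability at most
\[
\binom{\binom v2}{t}q^t\le\Big(\frac{3v^2q}{2t}\Big)^t\le(2vq)^t
\le(4wq)^{\beta v}.
\]
We have
$k(4wq)^\beta\le q^{-(2-\eps)}\cdot4q^{-\eps/4}\cdot q^{2-\eps/2}=4q^{\eps/4}$.
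Hence $A$ has a crowded subset with probability at most
$\sum_{v\ge1}(4q^{\eps/4})^v\le8q^{\eps/4}$.

Suppose that $A$ has no crowded subset. Let $S\subseteq B$ consist of at
most $2w$ pairs, and let them span $v$ vertices. Then $|S|\le\beta v$: this
is clear if $v>2w$, and otherwise it holds because these $v$ vertices are
not crowded. Given $G$ and $U$, a fresh random $k$-subset of $U$ contains
these $v$ vertices with probability at most $(k/u)^v\le\sigma^{|S|}$. So $S$
is not heavy.
\end{proof}

The next lemma is a standard calculation for planted dense subgraphs; see
\cite{AV14}.

\begin{lemma}\label{lem:dense-hide}
The graph $G\cup Z$ is within statistical distance $n^{-0.1}$ of
$G(n,1-q)$.
\end{lemma}

\begin{proof}
Given $U$, the pairs of $G\cup Z$ are independent. A pair is missing with
probability $q(1-\rho)$ if it lies inside $U$, and with probability $q$
otherwise. Let $J$ be the size of the intersection of two independent copies
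of $U$. Each pair inside the intersection contributes a factor
$1+\rho^2q/(1-q)\le e^{\rho^2}$ to the second moment of the density, and
each other pair contributes $1$. Since $\rho^2J\le1$,
\[
1+\chi^2\le\E\big[e^{\rho^2J^2/2}\big]\le\E[2^J]
=\sum_{j\ge0}\E\binom Jj\le\sum_{j\ge0}\binom uj\Big(\frac un\Big)^j
\le e^{u^2/n}\le1+2n^{-0.2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dense}]
Condition on $G$ and $U$, and let $f(Y)=C(G\cup Y)$ for $Y\subseteq V$. Then
$f(B)=C(G\cup K_A)$. We apply Theorem \ref{th:compare} with
$N=n\ge|V|$. We have $k^{1/\beta}\le1/q\le n^{\eps/100}$ and
$1/\beta-1/2\ge\eps/8$, while $32w^2\ln n\le n^{\eps/100}$. Therefore
\[
\theta\le n^{\eps/100}\cdot n^{\eps/100}\cdot u^{-\eps/8}\le n^{-\eps/40}.
\]
The size of $C$ is at most $s=4^{w+1}$, and
$s(2\theta^w+n^{-2w})\le12(4n^{-\eps/40})^w\le1/n$. Average over $G$ and
$U$, and use Lemmas \ref{lem:dense-spread} and \ref{lem:dense-hide}. This
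gives
\[
\gap_{k,1-q}(C)\le8n^{-a\eps/4}+2n^{-\eps/40}+n^{-1}+n^{-0.1}
\le n^{-a\eps/5}. \qedhere
\]
\end{proof}

\section{Open Problems}\label{sec:open}

The first problem is to find the right constant in the exponent. The upper
bound of \cite{Rossman14} suggests the following answer.

\begin{conjecture}
For fixed $k$ and $p=n^{-2/(k-1)}$, monotone circuits that compute
$\clique_k$ on $G(n,p)$ with probability $1-o(1)$ have size
$n^{k/4-O(1)}$ or more.
\end{conjecture}

We have not optimized the constant $1/70$, but tuning our parameters will
not bring it to $1/4$. The noise in Lemma \ref{lem:stars} can touch at most
about $\sqrt n$ vertices. Each vertex of a discarded term therefore
contributes at most $\sqrt n$ to the lower bound, and the hubs contribute
nothing.

\paragraph{Larger Planted Cliques.}
For $p=1/2$, our argument needs $B$ to be a clique that could occur by
chance, and it needs the hubs to have many common neighbors. These
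requirements give $b<2\log n$ and $h<\log n$, so it stops at $3\log n$. Do
monotone circuits need superpolynomial size to detect a planted clique of
size $100\log n$, or of size $n^{0.49}$?

\paragraph{Other Patterns.}
Theorem \ref{th:compare} and Lemma \ref{lem:stars} use nothing about
cliques. It would be interesting to know for which graphs a choice of hubs
gives a strong lower bound for subgraph isomorphism at the threshold.
Expanders of bounded degree are a natural test case.

\begin{thebibliography}{CFMSY26}

\bibitem[AB87]{AB87}
N.~Alon and R.~B. Boppana.
The monotone circuit complexity of Boolean functions.
\emph{Combinatorica}, 7(1):1--22, 1987.

\bibitem[AV14]{AV14}
E.~Arias-Castro and N.~Verzelen.
Community detection in dense random networks.
\emph{Annals of Statistics}, 42(3):940--969, 2014.

\bibitem[Ber82]{Berkowitz82}
S.~J. Berkowitz.
On some relationships between monotone and non-monotone circuit complexity.
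Technical report, University of Toronto, 1982.

\bibitem[BM25]{BM25}
J.~B{\l}asiok and L.~Meierh\"ofer.
Hardness of clique approximation for monotone circuits.
In \emph{CCC}, 2025.

\bibitem[BE76]{BE76}
B.~Bollob\'as and P.~Erd\H{o}s.
Cliques in random graphs.
\emph{Math. Proc. Cambridge Philos. Soc.}, 80(3):419--427, 1976.

\bibitem[CFMSY26]{CFMSY26}
B.~Cavalar, T.~Bor\'em Fabris, P.~Mukhopadhyay, S.~Srinivasan, and
A.~Yehudayoff.
Derandomized sunflowers and radical lower bounds.
arXiv:2611.23109, 2026.

\bibitem[CKR22]{CKR22}
B.~P. Cavalar, M.~Kumar, and B.~Rossman.
Monotone circuit lower bounds from robust sunflowers.
\emph{Algorithmica}, 84:3655--3685, 2022.

\bibitem[GMR13]{GMR13}
P.~Gopalan, R.~Meka, and O.~Reingold.
DNF sparsification and a faster deterministic counting algorithm.
\emph{Computational Complexity}, 22(2):275--310, 2013.

\bibitem[HR00]{HR00}
D.~Harnik and R.~Raz.
Higher lower bounds on monotone size.
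In \emph{STOC}, 2000.

\bibitem[Har60]{Harris60}
T.~E. Harris.
A lower bound for the critical probability in a certain percolation process.
\emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.

\bibitem[J{\L}R00]{JLR00}
S.~Janson, T.~{\L}uczak, and A.~Ruci\'nski.
\emph{Random Graphs}. Wiley, 2000.

\bibitem[Jer92]{Jerrum92}
M.~Jerrum.
Large cliques elude the Metropolis process.
\emph{Random Structures and Algorithms}, 3(4):347--359, 1992.

\bibitem[Kar76]{Karp76}
R.~M. Karp.
The probabilistic analysis of some combinatorial search algorithms.
In \emph{Algorithms and Complexity: New Directions and Recent Results},
pages 1--19. Academic Press, 1976.

\bibitem[Ku\v{c}95]{Kucera95}
L.~Ku\v{c}era.
Expected complexity of graph partitioning problems.
\emph{Discrete Applied Mathematics}, 57:193--212, 1995.

\bibitem[Raz85]{Razborov85}
A.~A. Razborov.
Lower bounds on the monotone complexity of some Boolean functions.
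\emph{Doklady Akademii Nauk SSSR}, 281(4):798--801, 1985.

\bibitem[Ros08]{Rossman08}
B.~Rossman.
On the constant-depth complexity of $k$-clique.
In \emph{STOC}, 2008.

\bibitem[Ros14]{Rossman14}
B.~Rossman.
The monotone complexity of $k$-clique on random graphs.
\emph{SIAM Journal on Computing}, 43(1):256--279, 2014.
Preliminary version in \emph{FOCS}, 2010.

\bibitem[Ros15]{Rossman15}
B.~Rossman.
Correlation bounds against monotone $\mathsf{NC}^1$.
In \emph{CCC}, 2015.

\end{thebibliography}

\appendix
\section{Proofs from Section \ref{sec:main}}\label{app:moment}

\begin{proof}[Proof of Fact \ref{fct:moment}]
Lowering $p$ only makes a $k$-clique less likely, so we may assume that
$\lambda=\Lambda$. Put $y=p^{(k-1)/2}=(\Lambda/\binom nk)^{1/k}$. From
$(n/k)^k\le\binom nk\le n^k$ we get
\[
\frac1n\le y\le\frac{\Lambda k}{n}\le n^{-0.99}.
\]
Let $X$ be the number of $k$-cliques, and let $J$ be the size of the
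intersection of two independent random $k$-subsets of $[n]$. By Chebyshev's
inequality,
\[
\pr[X=0]\le\frac{\E[X^2]}{\Lambda^2}-1\le\sum_{j=2}^kt_j,\qquad
\text{where } t_j=\pr[J=j]\,p^{-\binom j2}.
\]
For $j\le k/2$ we have $p^{-\binom j2}=y^{-j(j-1)/(k-1)}\le n^{j/2}$ and
$\pr[J=j]\le(k^2/n)^j$. Hence $t_j\le n^{-0.4j}$.

For $j>k/2$, write $i=k-j$. Then $\pr[J=j]\le(kn)^i/\binom nk$, and
\[
\binom k2-\binom j2=\frac{i(k+j-1)}2\ge\frac{3i}2\cdot\frac{k-1}2 .
\]
Using $\binom nk=\Lambda p^{-\binom k2}$, we obtain
\[
t_j\le\frac{(kn)^i\,p^{\binom k2-\binom j2}}{\Lambda}
\le\frac{(kn\,y^{3/2})^i}{\Lambda}\le\frac{n^{-0.4i}}{\Lambda}.
\]
Summing over both ranges gives
$\pr[X=0]\le O(n^{-0.8})+(1+o(1))/\Lambda\le2/\Lambda$.
\end{proof}

\end{document}
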